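\documentclass{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\tO}{\tilde O}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}

\title{When hill climbing is enough: a study of local search for planted bisection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Local search from a random start is the standard heuristic for graph partitioning, but its guarantees on the planted bisection model fall far short of the recovery threshold. For edge probabilities $p>q$ with $p$ constant, Jerrum and Sorkin proved that the Metropolis algorithm succeeds when $p-q\ge n^{-1/6+\varepsilon}$. They asked whether it succeeds down to the threshold scale $n^{-1/2}$, and whether plain hill climbing does. Carson and Impagliazzo reached the scale $n^{-1/4}$. In this paper, we answer both questions affirmatively. Hill climbing by random swaps finds the planted bisection in $O(n^2\log n)$ steps with high probability whenever $(p-q)/\sqrt p\ge n^{-1/2}(\log n)^{C}$. The same holds for the Metropolis algorithm at every temperature up to the square root of the average degree. The result covers sparse as well as dense graphs, and the condition is optimal up to the power of the logarithm.
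\end{abstract}

\section{Introduction}\label{sec:intro}
Local search is among the oldest and most widely used methods for partitioning a graph~\cite{KL,KGV,JAMS}. In its plainest form it keeps a bisection of the vertices, proposes to exchange two vertices on opposite sides, and accepts if the cut gets smaller. This is hill climbing. The Metropolis algorithm, which is simulated annealing at a fixed temperature, also accepts some exchanges that enlarge the cut. Both are normally started from a random bisection.

The usual test for such methods is the planted bisection model, or two-block stochastic blockmodel. There are $n$ vertices in two hidden classes of equal size, and edges appear with probability $p$ inside a class and $q<p$ across classes. The limits of this model are well understood. Exact recovery is possible only if $(p-q)/\sqrt p$ is at least of order $\sqrt{\log n/n}$~\cite{ABH,MNS}. Eigenvalue methods work at that scale~\cite{Boppana}, and purpose-built combinatorial algorithms come close to it~\cite{CK}.

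Much less is known about local search. For constant $p$, Jerrum and Sorkin~\cite{JS} proved that the Metropolis algorithm at a suitable temperature succeeds when $p-q\asymp n^{-a}$ with $a<1/6$. They left two questions open: whether annealing works in the remaining range $1/6\le a<1/2$, and whether hill climbing solves the same problem. Juels~\cite{Juels} treated hill climbing for $a=0$. Carson and Impagliazzo~\cite{CI} showed that generic randomized hill climbing succeeds for $a<1/4$. They also designed a special hill-climbing procedure that works for $p-q=\Omega(n^{-1/2}\log^3n)$. To our knowledge, $a<1/4$ is still the best range for the generic algorithm.

Related dynamics have received attention more recently. In~\cite{Louvain}, a version of the Louvain heuristic is shown to succeed when $(p-q)/\sqrt p\ge n^{-1/6+\varepsilon}$. In~\cite{LMRRW}, single-site Glauber dynamics is shown to reach constant correlation with the truth in polynomial time, already at a large constant signal-to-noise ratio. That argument relies on a high temperature, and it concerns partial recovery. For majority dynamics on Erd\H os--R\'enyi graphs of polynomial degree, \cite{GS} follows the small bias of a random start through any bounded number of synchronous rounds.

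Our starting point is the study of mean field variational inference by Sarkar, Wang and Mukherjee~\cite{SWM}. They explain the success of a random initialization in three steps. By anti-concentration, it has correlation of order $n^{-1/2}$ with the truth. The update is a low-rank population term plus a nearly Gaussian noise, so its average response multiplies this correlation by a large factor. Once the correlation is large enough, a spectral norm bound gives convergence. In their setting the amplification takes a single synchronous update, whose input is independent of the graph.

In this article, we carry that scheme over to local search and answer both questions of Jerrum and Sorkin, at all densities. The difficulty is that the amplification is now spread over many sequential steps, which revisit vertices and reuse edges. The signal is so small that revisits cannot be discarded as an error. We use two ideas to handle them. First, the pairs proposed during the amplification form a forest. On a forest, the effect of any one edge on the whole run can be cancelled exactly, by adjusting the edges to vertices that are never proposed. Second, we condition on the run and treat the planted labels as the random object. The cancellation is a switching in the spirit of~\cite{McKay}. Viewing an algorithm's transcript as an observation of the planted vector is familiar from query lower bounds~\cite{SER}, and our concentration lemma adapts Chatterjee's method~\cite{Chatterjee}.

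\section{Setup and preliminaries}\label{sec:setup}
Let $n$ be even. A \emph{bisection} is a vector $x\in\{\pm1\}^n$ with $\sum_ux_u=0$. The planted bisection $z$ is uniformly random, and we call $z_u$ the \emph{label} of $u$. Given $z$, the entries $A_{uv}=A_{vu}$, $u<v$, of the adjacency matrix are independent Bernoulli variables. Their mean is $p$ if $z_u=z_v$ and $q$ otherwise, and $A_{uu}=0$. We assume $0\le q<p\le p_0$ for a fixed $p_0<1$, and put
\[
\bar p=\frac{p+q}2,\qquad \eta=\frac{p-q}2,\qquad d=n\bar p,\qquad \lambda=\frac{n\eta}{\sqrt d}.
\]
Thus $\lambda\asymp\sqrt n\,(p-q)/\sqrt p$ is the signal-to-noise ratio, and $\lambda\le\sqrt d\le\sqrt n$.

Let $W$ be the matrix with entries $W_{uv}=A_{uv}-\bar p-\eta z_uz_v$. The \emph{overlap} of a bisection $x$ is $m(x)=\ip{x,z}$. Its local fields split into signal and noise:
\begin{equation}\label{eq:split}
Ax=\eta\, m(x)\,z+Wx .
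\end{equation}
We write $\cut(x)$ for the number of edges $uv$ with $x_u\ne x_v$.

\subsection{Swap updates for the two-block model}
The initial bisection $x^0$ is uniformly random and independent of $(z,A)$. At step $t$ we draw an ordered pair $(u_t,v_t)=(u,v)$ of distinct vertices uniformly at random. If the current bisection $x=x^{t-1}$ has $x_u=x_v$, nothing happens. Otherwise we propose to swap $u$ and $v$, which would change the cut by
\begin{equation}\label{eq:delta}
\Delta=x_u\sum_{w\ne u,v}(A_{uw}-A_{vw})x_w=x_u(Ax)_u+x_v(Ax)_v+2A_{uv}.
\end{equation}
The chance of an idle step does not depend on the state. Deleting idle steps gives the usual chain, which draws one vertex from each side.

We allow three acceptance rules.
\begin{enumerate}
\item \emph{Hill climbing} ($\beta=\infty$) accepts if $\Delta<0$, rejects if $\Delta>0$, and accepts ties with any fixed probability.
\item The \emph{Metropolis rule} at temperature $1/\beta$ accepts with probability $\min\{1,e^{-\beta\Delta}\}$.
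\item The \emph{heat-bath rule} at temperature $1/\beta$ accepts with probability $1/(1+e^{\beta\Delta})$.
\end{enumerate}
Each rule can be realized by accepting when $\Delta\le\tau_t$, for i.i.d.\ thresholds $\tau_t$. The threshold takes values in $\{0,-1/2\}$, is exponential, or is logistic, respectively. If $\beta\ge d^{-1/2}$, then $\P(|\tau_t|\le\sqrt d)\ge1/3$. We write $m_t=m(x^t)$.

\section{Main results}\label{sec:main}
This section contains the statements. Their proofs are given in the Appendix.

We first fix some notation. Let $L=\lceil\log n\rceil$ and $N_*=\lfloor nL^2/\lambda\rfloor$. The letters $c,C$ denote positive constants that depend only on $p_0$, and $n$ is large in terms of $p_0$. Throughout, we assume
\begin{equation}\label{eq:assume}
\lambda\ge L^{C_0},\qquad d^{-1/2}\le\beta\le\infty,
\end{equation}
where $C_0$ is a sufficiently large absolute constant.

The first proposition collects the static properties that we need.

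\begin{proposition}\label{prop:regular}
With probability $1-O(n^{-1/2})$, the triple $(A,z,x^0)$ is \emph{regular}, in the following sense.
\begin{enumerate}
\item $\|W\|\le C\sqrt d$ and $\|Wz\|_\infty\le C\sqrt{dL}$.
\item Each of the four classes of vertices defined by the value of $(x^0_u,z_u)$ has at least $n/5$ elements. In each class, the empirical law of $(Wx^0)_u$ is within Kolmogorov distance $C\lambda^{-1/4}$ of $N(0,\sigma_0^2)$, where $\sigma_0^2\asymp d$ is deterministic.
\end{enumerate}
For a regular triple, every bisection $x$ that differs from $z$ in $r$ places satisfies
\begin{equation}\label{eq:energy}
\cE(x):=\cut(x)-\cut(z)=\eta r(n-r)+O(r\sqrt{dL}).
\end{equation}
In particular, $z$ and $-z$ are the only minimum bisections.
\end{proposition}

\subsection{The three phases}\label{subsec:phases}
By \eqref{eq:split}, the signal in a local field is comparable to the noise when $|m|\approx n/\lambda$. A random start has $|m_0|\approx\sqrt n$, which can be far smaller. Our main technical result shows that the chain closes almost all of this gap within $N_*$ steps.

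\begin{proposition}[Amplification]\label{prop:amp}
There is an absolute constant $C_1$, not depending on $C_0$, such that the following holds with $K=L^{C_1}$. With probability $1-O(\lambda^{-1/4})$, some $t\le N_*$ satisfies $|m_t|\ge n/(\lambda K^2)$.
\end{proposition}

From this level on, a normal approximation of the noise is accurate enough.

\begin{proposition}[Crossing the noise level]\label{prop:cross}
Fix a regular triple. Start the chain from a bisection that differs from $x^0$ in at most $2N_*$ places and has $|m|\ge n/(\lambda K^2)$. With probability $1-O(1/n)$, it reaches $|m|\ge\lambda^{-1/3}n$ within $\lambda^{-1/4}n$ steps.
\end{proposition}

In the last phase the cut itself measures progress.

\begin{proposition}[Descent]\label{prop:descent}
Fix a regular triple. From any bisection with $|m|\ge\lambda^{-1/3}n$, the chain reaches $z$ or $-z$ within $Cn^2L$ steps with probability $1-O(1/n)$.
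\end{proposition}

\subsection{Recovery from a random start}\label{subsec:recovery}

\begin{theorem}[Convergence of local search]\label{thm:main}
Assume \eqref{eq:assume}, and run any of the three rules from a uniformly random bisection. With probability at least $1-C\lambda^{-1/4}$, the chain reaches the planted bisection within $Cn^2\log n$ steps, and this is the unique minimum bisection up to sign.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item No algorithm can recover $z$ exactly when $\lambda=o(\sqrt{\log n})$~\cite{MNS}. The condition on $\lambda$ is therefore optimal up to the value of $C_0$.
\item The theorem applies to sparse graphs. For example, if $q/p$ is a constant less than one, a polylogarithmic average degree suffices.
\item By \eqref{eq:energy}, hill climbing never leaves the planted bisection. The other two rules leave it with probability at most $e^{-\lambda/2}$ per step.
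\end{enumerate}
\end{remark}

The next corollary answers the two questions in~\cite{JS}.

\begin{corollary}\label{cor:JS}
Fix $p\in(0,1)$, and let $p-q\asymp n^{-a}$ with $0\le a<1/2$. Then hill climbing finds the minimum bisection in $O(n^2\log n)$ steps with probability $1-o(1)$. So does the Metropolis algorithm at any temperature up to $\sqrt{np/2}$.
\end{corollary}

\section{Discussion}\label{sec:conc}
We have shown that random swaps recover the planted bisection at every signal strength above a polylogarithmic multiple of the recovery threshold. The small overlap of a random start grows exponentially and approaches the noise level while only a vanishing fraction of the vertices has been touched. The search therefore has no time to become trapped. In particular, in this range annealing has no advantage over hill climbing for exact recovery.

We do not reach the threshold itself. We have not optimized $C_0$, and our method cannot go below $\lambda\approx\log n$. Below that level the amplification is expected to need a number of steps at least linear in $n$, and then the proposed pairs no longer form a forest of small trees. Whether hill climbing works down to $\lambda\asymp\sqrt{\log n}$ remains open. So do the cases of three or more classes and of best-gain rules such as that of Kernighan and Lin~\cite{KL}.

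\appendix
\section*{Appendix}
This appendix sets up the change of variables used for Proposition~\ref{prop:amp}, and then proves the results of Section~\ref{sec:main}.

We write $X=\tO(Y)$ if $|X|\le L^{C'}Y$ for an absolute constant $C'$ that does not depend on $C_0$. Since $C_0$ is chosen last, any fixed positive power of $\lambda$ dominates all such factors. A quantity is \emph{negligible} if it is at most $n^{O(1)}e^{-L^3}$ in absolute value. An event is \emph{very likely} if it fails with negligible probability.

\section{A change of variables along the schedule}\label{sec:change}

\paragraph{The schedule.}
Regard the first $N_*$ pairs $(u_t,v_t)$ as the edges of a multigraph, the \emph{schedule}. A step is \emph{isolated} if it shares no vertex with another of these steps. Call the schedule \emph{good} if it has the following properties.
\begin{itemize}
\item[(S1)] It is a forest whose trees have at most $L$ vertices.
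\item[(S2)] At most $n\lambda^{-5/4}$ steps are not isolated.
\item[(S3)] Among any $k\ge n^{1/3}$ consecutive steps, at least $k/3$ have $x^0_{u_t}\ne x^0_{v_t}$.
\end{itemize}
Put $\epsilon=N_*/n=\tO(1/\lambda)$. The expected number of cycles, counting repeated pairs, is at most $\sum_{k\ge2}(3\epsilon)^k$. The expected number of subtrees on $L+1$ vertices is at most $en(3e\epsilon)^L$. The expected number of steps that are not isolated is at most $5\epsilon N_*$. By the Markov and Chernoff inequalities, the schedule is good with probability $1-O(\lambda^{-1/4})$.

\paragraph{Reservoirs.}
In this section and in the proof of Proposition~\ref{prop:amp}, we take the labels to be independent uniform signs. We return to balanced labels at the end of that proof.

Fix $x^0$, a good schedule and the thresholds. Choose a set $T$ that contains all vertices of the schedule and has exactly $2N_*$ vertices on each side of $x^0$. Condition on the labels outside $T$. Very likely, each of the four values of $(x^0_w,z_w)$ is taken by at least $n/4-N_*-L^2\sqrt n$ vertices outside $T$, and we assume this. Choose disjoint \emph{reservoirs} $O_1,\dots,O_L$ outside $T$, each containing exactly
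\[
b_0=\lfloor(n/4-N_*-L^2\sqrt n)/L\rfloor
\]
vertices of each of the four kinds. Let $S\supset T$ be the set of vertices in no reservoir. Then $|S\setminus T|=\tO(\sqrt n)$ and $|S|=\tO(n/\lambda)$.

Let $Y$ be the restriction of $A$ to $S$. For $w\in T$ put
\[
\zeta^j_w=\sum_{o\in O_j}A_{wo}x^0_o,\qquad \zeta_w=\sum_{j=1}^L\zeta^j_w .
\]
Whatever the value of $z_w$, the variable $\zeta^j_w$ is the difference of two independent copies of $\mathrm{Bin}(b_0,p)+\mathrm{Bin}(b_0,q)$. So the $\zeta^j_w$ are i.i.d., symmetric, and independent of $Y$ and of the labels. Let $f$ be their mass function and $\sigma^2\asymp d/L$ their variance, and put $\sigma_*^2=L\sigma^2\asymp d$.

The reservoirs do not move during the first $N_*$ steps, and they contribute zero to the overlap. Hence $m_t=\sum_{w\in S}x^t_wz_w$. By \eqref{eq:delta}, a swap occurs at step $t$ exactly when $x^{t-1}_{u_t}\ne x^{t-1}_{v_t}$ and $x^{t-1}_{u_t}D_t\le\tau_t$, where
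\begin{equation}\label{eq:D}
D_t=\zeta_{u_t}-\zeta_{v_t}+I_t,\qquad I_t=\sum_{w\in S\setminus\{u_t,v_t\}}(Y_{u_tw}-Y_{v_tw})\,x^{t-1}_w .
\end{equation}

These formulas define the run for every $Y$ and all integer vectors $\zeta^j$. They also let us use fractional labels. Given labels in $[-1,1]$, let the $Y_{uw}$ be independent Bernoulli variables with means $p_{uw}=\bar p+\eta z_uz_w$, and keep the law of the $\zeta^j$ unchanged. A \emph{label law with $k$ frozen labels} gives prescribed values in $[-1,1]$ to $k$ vertices of $T$, and independent uniform signs to the other vertices of $T$, which we call \emph{free}.

\paragraph{The transcripts.}
Fix a horizon $N\le N_*$ and put
\[
M=M_N=\max\Big\{\sqrt n\,\lambda^{-1/4},\ \max_{t\le N}|m_t|\Big\},\qquad \omega=\omega_N=\frac{\lambda M}n .
\]
We will often use the relations
\begin{equation}\label{eq:scales}
\eta M=\sqrt d\,\omega,\qquad |T|\,\omega=\tO(M),\qquad \sqrt{\lambda/n}\le\lambda^{-1/4}\omega,\qquad \sqrt{|T|}=\tO(\lambda^{-1/4}M).
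\end{equation}

Consider the forest formed by the first $N$ steps. Deleting step $t$ splits its tree in two. Let $\kappa_t\in\{0,1\}^T$ be the indicator of the part that contains $u_t$. Then
\begin{equation}\label{eq:kappa}
\kappa_t(u_s)-\kappa_t(v_s)=\ind\{s=t\}\qquad(s,t\le N).
\end{equation}
For $1\le j\le L+1$ define
\[
H^j=\sum_{i=j}^L\zeta^i+\sum_{t\le N}I_t\kappa_t .
\]
By \eqref{eq:kappa}, $D_t=H^1_{u_t}-H^1_{v_t}$. So the trajectory $x^0,\dots,x^N$ is a function of $H^1$ alone. Also $\zeta^j=H^j-H^{j+1}$.

Let $\chi_t(w)=\ind\{w=u_t\}-\ind\{w=v_t\}$. For a pair $e=\{u,w\}\subset S$, the coefficient of $Y_e$ in \eqref{eq:D} is
\begin{equation}\label{eq:coef}
c_{e,t}=\big(\chi_t(u)x^{t-1}_w+\chi_t(w)x^{t-1}_u\big)\,\ind\{e\ne\{u_t,v_t\}\}.
\end{equation}
Put $k_e=\sum_{t\le N}c_{e,t}\kappa_t$. This vector is a function of $H^1$, and $\|k_e\|_1\le2L^2$ by (S1).

\begin{lemma}[Switching]\label{lem:switch}
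Fix $j\le L$ and $e\subset S$. Raise $Y_e$ from $0$ to $1$ and replace $\zeta^j$ by $\zeta^j-k_e$. This leaves the trajectory up to time $N$ and $H^1,\dots,H^j$ unchanged. It is a bijection from the configurations with $Y_e=0$ onto those with $Y_e=1$.
\end{lemma}
\begin{proof}
Suppose the two trajectories agree up to time $t-1$. Then $I_t$ increases by $c_{e,t}$, while $\zeta_{u_t}-\zeta_{v_t}$ decreases by $c_{e,t}$ by \eqref{eq:kappa}. So $D_t$ is unchanged, and the trajectories agree at time $t$. It follows that $H^1,\dots,H^j$ and $k_e$ are unchanged. The same argument applies to lowering $Y_e$ and adding $k_e$, which is therefore the inverse map.
\end{proof}

The next lemma gives the cost of a switching. The tilting argument follows~\cite{Pitman}.

\begin{lemma}\label{lem:ratio}
Let $\cZ_j$ be the very likely event $\|\zeta^j\|_\infty\le\sigma L^2$. On $\cZ_j$,
\[
R^\pm_e:=\prod_{w\in T}\frac{f(\zeta^j_w\mp k_e(w))}{f(\zeta^j_w)}=1\pm\frac{\ip{k_e,\zeta^j}}{\sigma^2}+\tO(1/d)=1+\tO(d^{-1/2}).
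\]
\end{lemma}
\begin{proof}
The event is very likely by Bernstein's inequality. The law proportional to $f(y)e^{sy}$ is a translate of a sum of independent Bernoulli variables. Its mean vanishes at $s=0$ and has derivative between $\sigma^2e^{-|s|}$ and $\sigma^2e^{|s|}$. For an integer $y$ with $|y|\le3\sigma L^2$, the tilt with mean $y$ is therefore $s_y=y/\sigma^2+O(y^2/\sigma^4)$.

By Darroch's theorem~\cite{Darroch}, if the mean of a sum of independent Bernoulli variables is an integer, then it is a mode. Applying this at $s_y$ and at $s_{y+1}$ gives $s_y\le\log(f(y)/f(y+1))\le s_{y+1}$. So $\log(f(y)/f(y+1))=y/\sigma^2+\tO(1/d)$ for $|y|\le2\sigma L^2$. Now sum at most $2L^2$ such terms and exponentiate.
\end{proof}

We denote the second-order part of $R_e^+$ by
\[
\varrho^j_e=\Big(R^+_e-1-\frac{\ip{k_e,\zeta^j}}{\sigma^2}\Big)\ind_{\cZ_j}.
\]
It is always $\tO(1/d)$, and it is a function of $H^1,\dots,H^{j+1}$.

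\section{Proofs of main results}

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
We use Theorem 5.2 of~\cite{LR}: if a graph has independent edges with probabilities at most $D/n$, and $D\ge\log n$, then $\|A-\E A\|\le C\sqrt D$ with probability at least $1-1/n$. Given $z$, we have $W=A-\E A-pI$, so $\|W\|\le C\sqrt d$. The bound on $\|Wz\|_\infty$ follows from Bernstein's inequality.

The class sizes are $(n\pm m_0)/4$, and $|m_0|\le n/5$ with probability $1-O(1/n)$. Condition on $z$ and $x^0$. Each $(Wx^0)_u$ has the same variance $\sigma_0^2\asymp d$ and mean $O(1)$. By the Berry--Esseen theorem, its law is within $O(d^{-1/2})$ of $N(0,\sigma_0^2)$. For $u\ne v$, the events $(Wx^0)_u\le y$ and $(Wx^0)_v\le y$ are independent given $A_{uv}$. Changing $A_{uv}$ changes each conditional probability by $O(d^{-1/2})$. Their covariance is thus $O(p/d)=O(1/n)$. So the empirical distribution function of a class has variance $O(1/n)$ at each point. Chebyshev's inequality at $\lceil\lambda^{1/4}\rceil$ equally spaced normal quantiles, with monotonicity, gives item 2. The failure probability is $O(\lambda^{3/4}/n)$.

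Finally, let $y=x-z$. Since $m(x)=n-2r$,
\[
4\cE(x)=z^\top Az-x^\top Ax=4\eta r(n-r)-2y^\top Wz-y^\top Wy .
\]
Here $\|y\|_1=2r$ and $\|y\|^2=4r$, which gives \eqref{eq:energy}. As $\eta n=\lambda\sqrt d$, we obtain
\begin{equation}\label{eq:energy2}
\eta nr/4\le\cE(x)\le2\eta nr\qquad\text{for }r\le n/2 .
\end{equation}
Together with $\cut(-x)=\cut(x)$, this proves uniqueness.
\end{proof}

\subsection{Proofs of results in Section~\ref{subsec:phases}}

For an isolated step $i$, the vector $\kappa_i$ is the indicator of $u_i$, and $H^1_{u_i}=\zeta_{u_i}+I_i$ for every horizon $N\ge i$. Let $\hat H_i$ be this number clipped to $[-\sigma_*L^2,\sigma_*L^2]$, and put
\[
\Gamma_i=-x^0_{u_i}\hat H_i\,\ind\{\text{a swap occurs at step }i\}.
\]
The proof of Proposition~\ref{prop:amp} rests on two estimates, which are established afterwards as Lemmas~\ref{lem:I} and~\ref{lem:window}. With probability $1-O(n^{-2})$, for all $0\le s<t\le N_*$,
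\begin{align}
I_t&=\tO\big(\sqrt d\,(\omega_t+\lambda^{-1/2})\big),\label{eq:I}\\
m_t-m_s&=\frac{4\eta}{\sigma_*^2}\sum_{\substack{s<i\le t\\ i\text{ isolated}}}m_{i-1}\Gamma_i+\tO\big((\lambda^{-1/4}+\omega_t)M_t\big).\label{eq:window}
\end{align}

\begin{proof}[Proof of Proposition~\ref{prop:amp}]
Let $K_0\ge L^3$ be a fixed power of $L$ that bounds the factors hidden in \eqref{eq:I} and \eqref{eq:window}. Put $K=K_0^3$ and $\ell=\lfloor n/(\lambda K)\rfloor\ge n^{1/3}$. We may assume $\lambda^{1/4}\ge K^2$. Fix $x^0$ and a good schedule, and let $\mathcal B$ be the event
\[
|m_0|\ge\sqrt n\,\lambda^{-1/4}\quad\text{and}\quad|m_t|<n/(\lambda K^2)\ \text{ for all }t\le N_* .
\]
We show that $\P(\mathcal B)=O(n^{-2})$ for independent labels. Work on $\mathcal B$ and assume \eqref{eq:I} and \eqref{eq:window}. Then $M_t=\max_{i\le t}|m_i|$ and $\omega_t\le K^{-2}$. Hence $|I_t|\le\iota:=\sqrt d/K$, and the error in \eqref{eq:window} is at most $2K_0K^{-2}M_t$.

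\textbf{Step 1: the coefficients $\Gamma_i$ are positive on average.}
An isolated step with $x^0_{u_i}=x^0_{v_i}$ has $\Gamma_i=0$. By (S2) and (S3), any $\ell$ consecutive steps include at least $\ell/4$ isolated steps with $x^0_{u_i}\ne x^0_{v_i}$. For such a step let $X_i=x^0_{u_i}(\zeta_{u_i}-\zeta_{v_i})$, and let $\hat\zeta_i$ be $\zeta_{u_i}$ clipped at the same level as $\hat H_i$. Since $|I_i|\le\iota$,
\[
\Gamma_i\ge-x^0_{u_i}\hat\zeta_i\,\ind\{X_i\le\tau_i\}-\iota-\sigma_*L^2\,\ind\{|X_i-\tau_i|\le\iota\}.
\]
With the thresholds regarded as random again, the right-hand sides are independent and $\tO(\sqrt d)$.

By symmetry, $\E[x^0_{u_i}\zeta_{u_i}\mid X_i]=X_i/2$, and $X_i$ is symmetric. So the Berry--Esseen theorem gives
\[
\E\big[-x^0_{u_i}\zeta_{u_i}\ind\{X_i\le\tau_i\}\big]\ge\tfrac12\,\E\big[X_i\ind\{X_i>|\tau_i|\}\big]\ge c\sqrt d .
\]
Clipping changes this by a negligible amount. The same theorem gives $\P(|X_i-\tau_i|\le\iota)=O(1/K)$, so the other two terms have mean $o(\sqrt d)$. By Hoeffding's inequality, we may assume that in every window of $\ell$ consecutive steps
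\begin{equation}\label{eq:gamma}
\sum_{i\text{ isolated}}\Gamma_i\ge c\,\ell\sqrt d .
\end{equation}

\textbf{Step 2: growth over one window.}
Suppose $m_0>0$; the other case is symmetric. Let $s+\ell\le N_*$ and assume $m_s\ge M_s/2$, which holds for $s=0$. In the window $(s,s+\ell]$,
\[
\frac{4\eta}{\sigma_*^2}\sum_{i\text{ isolated}}|\Gamma_i|\le\frac{CL^2}K .
\]
So \eqref{eq:window} gives $|m_t-m_s|\le K_0M_t/K$ for all $t$ in the window. It follows that $M_{s+\ell}\le2M_s\le4m_s$, and then that $|m_t-m_s|\le4m_s/K_0^2$.

Now apply \eqref{eq:window} with $t=s+\ell$. Replacing every $m_{i-1}$ by $m_s$ costs $o(m_s/K)$, and the error term is also $o(m_s/K)$. By \eqref{eq:gamma},
\[
m_{s+\ell}\ge(1+c/K)\,m_s .
\]
Moreover $M_{s+\ell}\le\max\{M_s,(1+4/K_0^2)m_s\}\le2m_{s+\ell}$, so the argument can be repeated. There are at least $KL^2/2$ disjoint windows, and $(1+c/K)^{KL^2/2}>n$. This contradicts $|m_t|\le n$. Hence $\P(\mathcal B)=O(n^{-2})$.

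\textbf{Step 3: balanced labels.}
Independent labels sum to zero with probability at least $c/\sqrt n$. Conditioning on this event gives the planted model, in which therefore $\P(\mathcal B)=O(n^{-3/2})$. In that model $(n+m_0)/4$ is hypergeometric, with point probabilities $O(n^{-1/2})$. So $\P(|m_0|<\sqrt n\,\lambda^{-1/4})=O(\lambda^{-1/4})$. Adding the probability that the schedule is not good completes the proof.
\end{proof}

We now prove the lemmas behind \eqref{eq:I} and \eqref{eq:window}. The first turns bounds on one-coordinate conditional means into concentration.

\begin{lemma}[Concentration]\label{lem:conc}
Let $\xi_1,\dots,\xi_k$ take values in $\{0,1\}$, let $\cF$ be a $\sigma$-field, and put $\pi_i=\P(\xi_i=1\mid\cF,(\xi_l)_{l\ne i})$. Let $a_i\in[-1,1]$ be $\cF$-measurable, and let $\Lambda,V\ge1$ be constants. Let $F$ be a function of $\cF$-measurable data and $\xi$ that changes by at most $\Lambda$ when one $\xi_i$ is changed. Suppose that, outside an event of probability $\delta$,
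\[
F\le\sum_ia_i(\xi_i-\pi_i)\qquad\text{and}\qquad\sum_i\pi_i\le V .
\]
Then $\P(F>4L^3\Lambda\sqrt V)\le e^{-L^3}+4k\delta$.
\end{lemma}
\begin{proof}
Put $h=2\Lambda\sqrt V$ and let $s\ge h$. Let $g$ be $0$ below $s$, $1$ above $s+h$, and linear in between. Write $F^{i,0},F^{i,1}$ for $F$ with $\xi_i$ set to $0,1$. Then
\[
\E\Big[g(F)\sum_ia_i(\xi_i-\pi_i)\Big]=\sum_i\E\big[a_i\pi_i(1-\pi_i)\big(g(F^{i,1})-g(F^{i,0})\big)\big]\le\frac{\Lambda V}h\,\P(F>s-h)+k\delta .
\]
The left side is at least $s\,(\P(F>s+h)-\delta)-k\delta$. Hence
\[
\P(F>s+h)\le\tfrac14\,\P(F>s-h)+3k\delta .
\]
Iterating over $s=h,3h,5h,\dots$ gives $\P(F>2ih)\le4^{-i}+4k\delta$. Take $i=L^3$.
\end{proof}

\begin{lemma}\label{lem:I}
For any fixed labels in $[-1,1]$ and $t\le N$, very likely $I_t=\tO(\sqrt d\,(\omega+\lambda^{-1/2}))$.
\end{lemma}
\begin{proof}
Write $I_t=\sum_ec_{e,t}Y_e$, where $e$ runs over the at most $2|S|$ pairs that appear in \eqref{eq:D}. Let $\cF$ be generated by $H^1$, by $\zeta^2,\dots,\zeta^L$, and by the other entries of $Y$. Then $\omega$ and the $c_{e,t}$ are $\cF$-measurable.

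Given $\cF$ and all entries of $Y$ except $Y_e$, only two configurations remain. They are related by the switching of Lemma~\ref{lem:switch} with $j=1$. By Lemma~\ref{lem:ratio}, on $\cZ_1$ the conditional probability of $Y_e=1$ is $\pi_e=p_e(1+\tO(d^{-1/2}))$. Now $\sum_ep_e=\tO(d/\lambda)$ and
\[
\Big|\sum_ec_{e,t}\,p_e\Big|\le2\eta(M+2)=O(\sqrt d\,\omega).
\]
So on $\cZ_1$ we have $|\sum_ec_{e,t}\pi_e|\le B$, for an $\cF$-measurable $B=\tO(\sqrt d\,(\omega+1/\lambda))$. Apply Lemma~\ref{lem:conc} to $F=\pm I_t-B$, with $\Lambda=1$ and $V=\tO(d/\lambda)$.
\end{proof}

For the next two lemmas, fix $j\le L$, a vertex $u\in T$, and a label law for the other vertices. Let $\P_\theta$ be the law in which $z_u$ is frozen at $\theta\in[-1,1]$. Put
\[
y=\big(H^1,\dots,H^j,(z_w)_{w\ne u}\big).
\]

\begin{lemma}[Dependence on one label]\label{lem:score}
There is a random variable $\Sigma$ with $|\Sigma|\le n^{O(1)}$ such that $\frac{\mathrm d}{\mathrm d\theta}\E_\theta G-\E_\theta[G\Sigma]$ is negligible for every function $G$ of $y$ with $|G|\le1$. It has the form
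\begin{equation}\label{eq:score}
\Sigma=\frac\eta{\sigma^2}\sum_{t\le N}\chi_t(u)\,m_{t-1}\ip{\kappa_t,\zeta^j}+\eta\sum_{w\in T\setminus\{u\}}z_w\varrho^j_{uw}+\mathrm{Rem},
\end{equation}
where very likely $\mathrm{Rem}=\tO(\lambda^{-1/4}\omega)$. All bounds are uniform in $\theta$, $j$ and the label law.
\end{lemma}
\begin{proof}
Condition on the labels. For $e=\{u,w\}$, let $\partial_e$ be the expectation of $G$ with $Y_e$ set to $1$, minus its expectation with $Y_e$ set to $0$. Then
\[
\frac{\mathrm d}{\mathrm d\theta}\E_\theta G=\eta\sum_{w\in S\setminus\{u\}}z_w\,\partial_{uw}.
\]
The switching preserves $G$. It matches a configuration outside $\cZ_j$ with one that has $\|\zeta^j\|_\infty>\sigma L^2/2$, and these have negligible total weight. So, up to negligible errors, $\partial_e$ equals the expectation of $G(R_e^+-1)\ind_{\cZ_j}$ with $Y_e$ set to $0$. It also equals the expectation of $G(1-R_e^-)\ind_{\cZ_j}$ with $Y_e$ set to $1$. Average these two expressions with weights $1-p_e$ and $p_e$, and use Lemma~\ref{lem:ratio}. This proves the first claim with
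\[
\Sigma=\frac\eta{\sigma^2}\sum_{w\in S\setminus\{u\}}z_w\ip{k_{uw},\zeta^j}+\eta\sum_{w\in S\setminus\{u\}}z_w\varrho^j_{uw}+\tO(\eta/d)\sum_{w\in S\setminus\{u\}}Y_{uw}.
\]

Very likely $\sum_wY_{uw}=\tO(d/\lambda)$, so the last term is $\tO(\sqrt d/n)$. The vertices of $S\setminus T$ contribute $\tO(\eta\sqrt n/d)$ to the second term. Both quantities are $\tO(n^{-1/2})$.

For the first term, \eqref{eq:coef} gives
\[
\sum_{w\in S\setminus\{u\}}z_w\,c_{uw,t}=
\begin{cases}
\chi_t(u)\,(m_{t-1}+O(1)),&u\in\{u_t,v_t\},\\
x^{t-1}_u\,(z_{u_t}-z_{v_t}),&\text{otherwise.}
\end{cases}
\]
The steps that involve $u$ yield the first term of \eqref{eq:score}, with an error $\tO(\lambda/n)$ on $\cZ_j$. The other steps form at most $L+1$ intervals, on each of which $x^{t-1}_u$ is constant. On one such interval,
\[
\sum_t(z_{u_t}-z_{v_t})\ip{\kappa_t,\zeta^j}
\]
is a linear form in $\zeta^j$. Its coefficients are bounded by $2L$ and are independent of $\zeta^j$. By Bernstein's inequality it is very likely $\tO(\sigma\sqrt{|T|})$. These steps therefore contribute $\tO(\sqrt{\lambda/n})$. By \eqref{eq:scales}, all the errors are $\tO(\lambda^{-1/4}\omega)$.
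\end{proof}

\begin{lemma}[Posterior mean of one label]\label{lem:post}
Let $\Sigma$ be a random variable, and let $\mu$ and $b\ge1/n$ be functions of $y$, with $|\Sigma|,|\mu|\le n^{O(1)}$. Suppose that for all $\theta$ and all functions $G$ of $y$ with $|G|\le1$,
\[
\Big|\frac{\mathrm d}{\mathrm d\theta}\E_\theta G-\E_\theta[G\Sigma]\Big|\le\delta\qquad\text{and}\qquad\P_\theta(|\Sigma-\mu|>b)\le\delta .
\]
If $z_u$ is a uniform sign, then outside an event of probability $n^{O(1)}\delta$,
\[
\big|\E[z_u\mid y]-\mu\big|\le C\big(b+\min\{|\mu|,\mu^2\}\big).
\]
\end{lemma}
\begin{proof}
If $|\mu|+b>1$, the bound is trivial because $|z_u|\le1$. Let $P_\theta(y)$ be the mass function of $y$, and put $\bar P=(P_1+P_{-1})/2$ and
\[
\varepsilon(y)=\int_{-1}^1\big(|P_\theta'-\mu P_\theta|-bP_\theta\big)_+\,\mathrm d\theta .
\]
The hypotheses give $\sum_y\varepsilon(y)\le n^{O(1)}\delta$. If $|\mu|+b\le1$, Gronwall's inequality gives $|P_\theta-\bar P|\le C(|\mu|+b)\bar P+C\varepsilon$ for all $\theta$. Integrating $P'_\theta$ then gives
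\[
P_1-P_{-1}=2\mu\bar P+O\big((b+\mu^2)\bar P+\varepsilon\big).
\]
Now $\E[z_u\mid y]=(P_1-P_{-1})/(2\bar P)$. By Markov's inequality, $\varepsilon/\bar P\le1/n$ outside an event of probability $n^{O(1)}\delta$.
\end{proof}

In our applications $\mu$ and $b$ are built from $m_t$ and $M$, which also depend on $z_u$. We evaluate them at $z_u=0$ when we apply Lemma~\ref{lem:post}. For a fixed trajectory this changes $m_t$ and $M$ by at most $1$. The resulting error is $\tO(\lambda/n)$, which is absorbed by $\tO(\lambda^{-1/4}\omega)$.

It remains to control the second term of \eqref{eq:score}. It is a sum of labels with coefficients that depend on one more reservoir. We bound all such sums together, gaining a factor $\tO(d^{-1/2})$ with each reservoir.

\begin{lemma}[Signed sums]\label{lem:signed}
There is $K_1=\tO(1)$ with the following property. Let $1\le j\le L+1$, take a label law with fewer than $j$ frozen labels, and let $a\in[-1,1]^T$ be a function of $H^1,\dots,H^j$. Then
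\[
\P\Big(\Big|\sum_{w\in T}a_wz_w\Big|>K_1M+3^{j-L-1}n\Big)\le\delta_j:=n^{C(L+1-j)}e^{-L^3}.
\]
\end{lemma}
\begin{proof}
We use downward induction on $j$, with a value $K_1\le\sqrt d$ chosen below. The case $j=L+1$ is trivial. Let $j\le L$, and let $B=K_1M+3^{j-L}n$ be the bound at level $j+1$.

Take a free vertex $u$ and freeze its label at $\theta$. On $\cZ_j$, the first term of \eqref{eq:score} is $\tO(\omega)$. The coefficients $\varrho^j_{uw}$ are $\tO(1/d)$ and are functions of $H^1,\dots,H^{j+1}$. By the induction hypothesis, the second term is $\tO(\eta B/d)$ outside an event of probability $\delta_{j+1}$. Lemma~\ref{lem:post} with $\mu=0$ shows that, outside an event of probability $n^{O(1)}\delta_{j+1}$, all free $u$ satisfy
\begin{equation}\label{eq:bias}
\big|\E[z_u\mid y]\big|\le b:=K_2\,\frac\lambda n\Big(M+\frac B{\sqrt d}\Big).
\end{equation}
Here $K_2=\tO(1)$ depends on neither $j$ nor $K_1$.

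Apply Lemma~\ref{lem:conc} to the variables $\xi_u=(1+z_u)/2$ for free $u$, with $\cF=\sigma(H^1,\dots,H^j)$, $V=|T|$ and
\[
F=\frac12\Big(\pm\sum_{u\text{ free}}a_uz_u-|T|\,b\Big).
\]
With $H^1$ fixed, changing one label changes $M$ by at most $2$. Since $|T|\lambda/n\le4L^2$ and $K_1\le\sqrt d$, we may take $\Lambda=\tO(1)$. The frozen labels contribute at most $L$ to the sum. By \eqref{eq:scales}, outside an event of probability $\delta_j$,
\[
\Big|\sum_{w\in T}a_wz_w\Big|\le K_3\big(M+B/\sqrt d\big),
\]
where $K_3=\tO(1)$ again depends on neither $j$ nor $K_1$. Choose $K_1=2K_3$. By \eqref{eq:assume} we have $K_3\le\sqrt d/3$, so the right side is at most $K_3M+B/3\le K_1M+3^{j-L-1}n$.
\end{proof}

\begin{lemma}[Increments of the overlap]\label{lem:window}
With no frozen labels, \eqref{eq:window} holds for all $0\le s<t\le N_*$ with probability $1-O(n^{-2})$.
\end{lemma}
\begin{proof}
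Fix $s<t$, and take the horizon $N=t$ and the level $j=1$. Each exceptional event below has probability at most $n^{O(L)}e^{-L^3}$, so a union bound over $u,s,t$ suffices.

The bound of Lemma~\ref{lem:signed} at level $2$ is $K_1M+3^{1-L}n=\tO(M)$. So the second term of \eqref{eq:score} is $\tO(\omega/\sqrt d)$, and \eqref{eq:bias} gives
\begin{equation}\label{eq:crude}
\E[z_u\mid y]=\tO(\omega)\qquad\text{for every }u\in T.
\end{equation}

Now let $u$ belong to an isolated step $i\le t$. The first term of \eqref{eq:score} is then $\eta\chi_i(u)m_{i-1}\zeta^1_{u_i}/\sigma^2$. Both $G$ and $m_{i-1}$ are functions of $(\zeta,Y,z)$, and $\E_\theta[\zeta^1\mid\zeta,Y,z]=\zeta/L$ by exchangeability. We may therefore replace this term by $\eta\chi_i(u)m_{i-1}\zeta_{u_i}/\sigma_*^2$ without changing $\E_\theta[G\Sigma]$.

Very likely $|\zeta_{u_i}|\le\sigma_*L^2$, and then $|\hat H_i-\zeta_{u_i}|\le\min\{|I_i|,2\sigma_*L^2\}$. Note that $\hat H_i$ is a function of $H^1$. Lemmas~\ref{lem:I} and~\ref{lem:post} give
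\begin{equation}\label{eq:fine}
\E[z_u\mid y]=\mu_u+\tO\big(\omega\,(\lambda^{-1/4}+\min\{1,\omega\})\big),\qquad\mu_u=\frac\eta{\sigma_*^2}\,\chi_i(u)\,m_{i-1}\hat H_i .
\end{equation}
Let $b_u$ be the error bound in \eqref{eq:fine} for these vertices. For all other vertices, put $\mu_u=0$ and let $b_u$ be the bound in \eqref{eq:crude}.

Let $a=(x^t-x^s)/2$. This is a function of $H^1$, and $m_t-m_s=2\sum_ua_uz_u$. Apply Lemma~\ref{lem:conc} with $\cF=\sigma(H^1)$, $V=|T|$ and
\[
F=\frac12\Big(\pm\sum_ua_u(z_u-\mu_u)-\sum_u|a_u|b_u\Big).
\]
Changing one label changes each $\mu_u$ and $b_u$ by $\tO(\lambda/n)$, so $\Lambda=\tO(1)$. We obtain
\[
\Big|m_t-m_s-2\sum_ua_u\mu_u\Big|\le2\sum_u|a_u|b_u+\tO(\sqrt{|T|}).
\]
By \eqref{eq:scales}, the last term and the vertices of isolated steps contribute $\tO((\lambda^{-1/4}+\omega)M)$. By (S2), at most $2n\lambda^{-5/4}$ other vertices have $a_u\ne0$, and they contribute $\tO(\lambda^{-1/4}M)$.

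Finally, a swap at an isolated step $i\in(s,t]$ gives $a_{u_i}=-x^0_{u_i}$ and $a_{v_i}=x^0_{u_i}$. So $2\sum_ua_u\mu_u$ is the main term of \eqref{eq:window}.
\end{proof}

We now return to balanced labels.

\begin{proof}[Proof of Proposition~\ref{prop:cross}]
Put $m^*=n/(\lambda K^2)$. Replacing $z$ by $-z$ if necessary, assume that the overlap starts positive. During the steps considered, the state differs from $x^0$ in at most $4\lambda^{-1/4}n$ places. Let $x$ be any such bisection with $m^*/2\le m=m(x)\le\lambda^{-1/3}n$.

We have $\|W(x-x^0)\|^2\le Cd\lambda^{-1/4}n$. So all but $C\lambda^{-1/12}n$ coordinates of $W(x-x^0)$ are at most $\lambda^{-1/12}\sqrt d$ in absolute value. By regularity, in each class defined by $(x_u,z_u)$, the empirical law of $(Wx)_u$ is within Kolmogorov distance $O(\lambda^{-1/12})$ of $N(0,\sigma_0^2)$.

The overlap changes only if both swapped vertices are misplaced, when it rises by $4$, or if both are correctly placed, when it falls by $4$. Each kind of swap is proposed with probability $1/8+O(\lambda^{-1/3})$. Let $g$ be standard normal and put $\Psi(s)=\P(s+\sqrt2\sigma_0g\le\tau_1)$. By \eqref{eq:split} and \eqref{eq:delta}, the two kinds are accepted with probabilities $\Psi(-2\eta m)$ and $\Psi(2\eta m)$, up to $O(\lambda^{-1/12})$.

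Since $\P(|\tau_1|\le\sqrt d)\ge1/3$, we have $\Psi(-s)-\Psi(s)\ge c\min\{1,s/\sqrt d\}$ for $s>0$. Also $2\eta m\ge\sqrt d/K^2$. The expected increment of the overlap is therefore at least $\alpha:=cK^{-2}$.

Stop the chain when the overlap leaves $[m^*/2,\lambda^{-1/3}n]$. By Azuma's inequality, outside an event of probability $n\exp(-c\alpha m^*)=O(1/n)$, the overlap after $k$ steps exceeds $m^*/2+\alpha k/2$ for all $k\le\lambda^{-1/4}n$ up to the stopping time. So the overlap does not leave the interval from below. As $\alpha\lfloor\lambda^{-1/4}n\rfloor/2>\lambda^{-1/3}n$, it leaves from above within the stated time.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:descent}]
Let $x$ have overlap $m\ge\lambda^{-1/3}n$ and $r\ge2$ misplaced vertices. We show that with probability $1-O(n^{-2})$, the chain started at $x$ halves the number of misplaced vertices within $t_x=CLn^3/(rm)\le n^3$ steps. Call a step a \emph{large drop} if it lowers the cut by at least $g=\eta m/4$.

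For finite $\beta$, the chain is reversible with respect to $\pi(y)=e^{-\beta\cE(y)}/Z$. Since $\beta\eta n\ge\lambda$, \eqref{eq:energy2} gives $Z\le4$, and hence $\pi(x)\ge e^{-2\beta\eta nr}/4$.

\textbf{Step 1: the overlap stays above $m/2$.}
If $|m(y)|\le m/2$, then \eqref{eq:energy} gives
\[
\cE(y)-\cE(x)\ge\tfrac3{16}\eta m^2-Cn\sqrt{dL}\ge\tfrac18\lambda^{1/3}n\sqrt d .
\]
Hill climbing never visits such a $y$. For finite $\beta$, the chance of being at $y$ at a given time is at most $\pi(y)/\pi(x)\le\exp(-\lambda^{1/3}n/8)$. Take a union bound over at most $2^n$ states and $n^3$ times. The overlap moves by at most $4$ per step, so it cannot jump over this region.

\textbf{Step 2: there are fewer than $k=\lceil24nr/m\rceil$ large drops.}
For hill climbing this follows from $\cE\ge0$ and $\cE(x)\le2\eta nr$. For finite $\beta$, first start the chain from $\pi$. By time reversal, $k$ large drops in $n^3$ steps are as likely as $k$ steps that each raise the cut by at least $g$. The latter has probability at most $(n^3e^{-\beta g})^k\le e^{-\beta gk/2}$, because $\beta g\ge\lambda^{2/3}/4$. From the start $x$, the probability is therefore at most $e^{-\beta gk/2}/\pi(x)\le4e^{-\beta\eta nr}\le4e^{-\lambda}$.

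\textbf{Step 3: large drops are frequent until $r$ is halved.}
Let $y$ have overlap at least $m/2$ and $r'\ge r/2$ misplaced vertices. By \eqref{eq:split},
\[
z_u(Ay)_u\ge\eta m/2-\|Wz\|_\infty-|(W(y-z))_u| .
\]
We have $\eta m\ge\lambda^{2/3}\sqrt d$ and $\|W(y-z)\|^2\le Cdr'$. So $z_u(Ay)_u\ge\eta m/4$ for all but at most $r'/4$ vertices. Each side contains $r'/2$ misplaced vertices, and at least $r'/4$ of them satisfy this bound. By \eqref{eq:delta}, swapping two of these from opposite sides changes the cut by at most $-\eta m/2+2\le-g$. Such a swap is accepted with probability at least $1/2$. Hence the next step is a large drop with probability at least $cr^2/n^2$.

By Chernoff's inequality, a binomial variable with parameters $t_x$ and $cr^2/n^2$ is at least $k$ with probability $1-n^{-2}$, if the constant in $t_x$ is large. Together with Steps 1 and 2, this proves the halving claim.

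Now iterate the claim, at most $\log_2n$ times. Only the first stage can have $m<n/2$. In that case $r>n/4$, and the stage lasts $O(nL\lambda^{1/3})$ steps. Every other stage lasts $O(n^2L/r)$ steps, and $r$ at least halves each time. The total is $O(n^2L)$. A negative initial overlap is handled by replacing $z$ with $-z$.
\end{proof}

\subsection{Proofs of results in Section~\ref{subsec:recovery}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:regular} and~\ref{prop:amp}, with probability $1-O(\lambda^{-1/4})$ the triple $(A,z,x^0)$ is regular and $|m_t|\ge n/(\lambda K^2)$ for some $t\le N_*$. At the first such time the state differs from $x^0$ in at most $2N_*$ places. Given the triple, the process is a Markov chain. Apply Propositions~\ref{prop:cross} and~\ref{prop:descent} in turn, using the strong Markov property. Uniqueness is part of Proposition~\ref{prop:regular}.
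\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:JS}]
Here $\lambda\asymp n^{1/2-a}$ and $d\ge np/2$, so \eqref{eq:assume} holds for large $n$.
\end{proof}

\end{document}
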